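\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\ee}{\varepsilon}
\newcommand{\hM}{\widehat M}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}

\title[Circle maps with an asymmetric singular point]{Circle maps with an
asymmetric singular point: Proving rigidity with a decreasing energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider circle homeomorphisms which are smooth except at one point, where they
behave like $x^r$ on the right and like $-e^a|x|^r$ on the left. We prove that two
such maps with the same rotation number of bounded type are $C^{1+\alpha}$
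conjugate whenever $a^2<\pi^2(r-1)(r^3-1)/r$. At a cubic point this allows the two
one-sided coefficients to differ by any factor up to $4\cdot 10^5$.

The condition on $a$ comes from an exact computation of how the singular point
changes the Weil--Petersson energy of a vector field.
\end{abstract}

\maketitle

\section{Introduction}

Our subject is a rigidity problem for circle maps, together with the linear equation
\begin{equation}\label{eq:main}
v\circ f-f'\,v=Y\circ f+b,\qquad v(0)=0,
\end{equation}
to which it reduces. Here $f$ is a circle homeomorphism with a singular point at $0$,
the function $Y$ is given, and we look for a number $b$ and a vector field $v$ of
class $C^{1+\alpha}$. We begin by explaining where this equation comes from. For
background on circle maps, see \cite{dFG}.

The numerical work of \cite{FKS,ORSS} suggested that the small scale geometry of a
critical circle map depends only on its rotation number and on the type of its
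critical point. Rigidity is the strong form of this statement: two maps with the
same data should be smoothly conjugate. The singular points which are homogeneous
of degree $r$ are modelled on
\begin{equation}\label{eq:P}
P(x)=P_{r,a}(x):=\begin{cases} x^r,& x\geq 0,\\ -e^a|x|^r,& x<0.\end{cases}
\end{equation}
Both the exponent $r$ and the asymmetry $a$ are invariant under $C^1$ changes of
coordinates. There are well developed rigidity theories for analytic critical points
($a=0$ and $r$ odd) and for break points ($r=1$). The first rests on holomorphic
dynamics, the second on the fact that renormalizations approach M\"obius maps.

We are concerned with the case $r\neq1$, $a\neq0$, where neither tool is available.
The two halves of $P$ do not continue each other analytically, even for $r=3$, and
the limits of renormalization are not M\"obius. We know of no earlier rigidity
theorem in this case. We prove one for bounded type and an explicit range of $a$,
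whose width grows like $r^{3/2}$. Larger asymmetries remain open.

Suppose that we join two given maps by a path $f_t$ along which the rotation number
is constant. If the conjugacies from $f_0$ to $f_t$ are the flow of a time dependent
vector field $v_t$, then $\dot f_t=v_t\circ f_t-f_t'v_t$, which has the form
\eqref{eq:main}. Conversely, $C^{1+\alpha}$ solutions can be integrated to a
$C^{1+\alpha}$ conjugacy. Write
$$f^*w:=\frac{w\circ f}{f'},\qquad c:=f(0),\qquad Tw:=f^*\bigl(w-w(c)\bigr).$$
For $r>1$, equation \eqref{eq:main} at $x=0$ gives $b=v(c)-Y(c)$, and we arrive at
the fixed point problem
$$v=T(v-Y).$$

The difficulty is to find a norm which $T$ does not expand. We use the energy
$$E(w):=\int w\cdot|D|^3w\,dx,\qquad |D|:=\sqrt{-d^2/dx^2},$$
on the line and on the circle. Smooth changes of coordinates preserve it up to terms
of lower order. The singular point decreases it, and the loss controls the distance
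of $v$ from a linear function at all scales around $0$ at once. The dynamics then
carries this information to the rest of the circle.

\section{Main Theorem}

\subsection{The class of maps}
Let $r>0$ and $a\in\RR$. An increasing map $f$ has \emph{type $(r,a)$} at a point
$x_0$ if, for small $x$,
\begin{equation}\label{eq:type}
f(x_0+x)=f(x_0)+\lambda P(x)\bigl(1+e(x)\bigr),\qquad
|e^{(j)}(x)|\leq C_j|x|^{\ee-j}\quad(j\geq0),
\end{equation}
with some $\lambda>0$ and $0<\ee\leq1$. The values of $e$ on the two sides of $0$
need not be related. For example, $\psi\circ P\circ\phi$ has type $(r,a)$ at $0$ if
$\phi$ and $\psi$ are smooth increasing diffeomorphisms and $\phi(0)=0$.

Let $\cC(r,a)$ be the set of orientation preserving homeomorphisms of $\TT=\RR/\ZZ$
which have type $(r,a)$ at $0$ and are $C^\infty$ with positive derivative elsewhere.
An irrational number has \emph{bounded type} if its partial quotients are bounded.

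\begin{thm}\label{thm:main}
Assume that
\begin{equation}\label{eq:cond}
|a|<a_*(r):=\pi\sqrt{\frac{(r-1)(r^3-1)}{r}}.
\end{equation}
If $f,g\in\cC(r,a)$ have the same rotation number, and this number has bounded type,
then there are $\alpha>0$ and a $C^{1+\alpha}$ diffeomorphism $h$ of $\TT$ with
$$h\circ f=g\circ h,\qquad h(0)=0.$$
\end{thm}

Note that \eqref{eq:cond} excludes $r=1$ but allows $r<1$. The theorem also covers
critical points accompanied by breaks on the same orbit.

\begin{cor}\label{cor:mixed}
Let $f$ and $g$ be orientation preserving circle homeomorphisms with the same rotation
number of bounded type. Suppose that, for $0\leq j\leq N$, they have type $(r_j,a_j)$
at $f^j(0)$ and $g^j(0)$ respectively, and that they are $C^\infty$ with positive
derivative elsewhere. If
$$r:=r_0\cdots r_N,\qquad a:=\sum_{j=0}^N a_j\,r_{j+1}\cdots r_N$$
satisfy \eqref{eq:cond}, then the conclusion of Theorem \ref{thm:main} holds.
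\end{cor}

\begin{rem}
Let $q_n$ be the denominators of the convergents of the rotation number. Theorem
\ref{thm:main} implies that the scaling ratios $|f^{q_{n+1}}(0)|/|f^{q_n}(0)|$ of $f$
and those of $g$ differ by an amount which is exponentially small in $n$. In this
sense they are universal.
\end{rem}

\subsection{Related work}
For $a=0$ and odd $r$, rigidity of analytic maps is due to de Faria and de Melo
\cite{dFdM} for bounded type, and to Khanin and Teplinsky \cite{KT}, using \cite{Ya},
in general. Smooth maps are treated in \cite{GdM,GMdM}. Some arithmetic condition is
needed for a $C^{1+\alpha}$ conjugacy \cite{dFdM}. Gorbovickis and Yampolsky
\cite{GY} reach exponents close to odd integers by perturbation, again with $a=0$.
For break points see \cite{KK,KKM,GGY}. The asymmetry was studied as a parameter of
universality classes of unimodal maps in \cite{MO}. Smania \cite{Sm} has recently
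proved monotonicity of entropy for $|x|^r+c$ by real methods of a different kind.

Several of our tools are classical. Deformations inside a topological class are
studied through equations like \eqref{eq:main} in \cite{BS}. The operator $T$ is the
linearization of Thurston's pullback, as in \cite{Ts,LSvS}. The energy $E$ is, up to
a constant and a lower order term, the Weil--Petersson form on vector fields
\cite{NV}. Deducing exponential decay from square summability is an idea of Datko
\cite{Da}.

\section{Energy Estimates and Proofs}

We first compute the loss of energy for the model $P$ and transfer it to the circle.
Then we use it to solve $v=\kappa T(v-Y)$ for $\kappa<1$, with bounds which survive as
$\kappa\to1$. Until the proof of Theorem \ref{thm:main} we assume $r>1$ and
\eqref{eq:cond}. Vector fields are real, and $E(\cdot,\cdot)$ is the bilinear form
belonging to $E$.

\subsection{The loss of energy}
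For a function $u$ on $\RR$ put
$$\mathcal D(u):=\int_0^\infty\Bigl(\inf_{\nu\in\RR}\int_{-\delta}^{\delta}
|u(x)-\nu x|^2dx\Bigr)\frac{d\delta}{\delta^4}.$$

\begin{prop}\label{prop:model}
There is $C=C(r,a)$ such that
$$E(P^*w)+C^{-1}\mathcal D(P^*w)\leq E(w)
\qquad\text{for all } w\in C_c^\infty(\RR\setminus\{0\}).$$
\end{prop}

\begin{proof}
Write $w(\pm e^s)=\pm e^sh_\pm(s)$, and put $g_+:=h_+$, $g_-:=h_-(\cdot+a)$ and
$u:=P^*w$. Then $u(x)=x\,g_\pm(r\log|x|)/r$ for $\pm x>0$, so that
$$w'(\pm e^s)=(h_\pm+h_\pm')(s),\qquad u'(\pm e^{s/r})=(g_\pm/r+g_\pm')(s).$$
Now $E(w)$ is the Dirichlet integral of the harmonic extension of $w'$ to the upper
half plane, and this integral is conformally invariant. On a strip of width $W$, with
boundary values $\varphi_\pm$, it equals
$$\frac1{2\pi}\int\frac{k}{\sinh kW}\Bigl(\cosh kW\,(|\hat\varphi_+|^2+|\hat\varphi_-|^2)
-2\Re\hat\varphi_+\overline{\hat\varphi_-}\Bigr)dk .$$
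We take $W=\pi$ for $w$ and $W=\pi r$ for $u$. With the notation
$$B_r:=\frac{k(k^2+r^{-2})}{\sinh\pi rk},\quad
p:=B_1\cosh\pi k-B_r\cosh\pi rk,\quad z:=B_1e^{ika}-B_r,$$
we have $p>0$ and
\begin{align}
2\pi\bigl(E(w)-E(u)\bigr)
&=\int\Bigl(p\,(|\hat g_+|^2+|\hat g_-|^2)-2\Re z\hat g_+\overline{\hat g_-}\Bigr)dk
\notag\\
&=\int\Bigl(p\,\Bigl|\hat g_--\frac zp\,\hat g_+\Bigr|^2
+\frac{p^2-|z|^2}{p}\,|\hat g_+|^2\Bigr)dk.\label{eq:loss}
\end{align}

The main point is the sign of
$$p^2-|z|^2=k^2(1-r^{-2})^2-2B_1B_r\bigl(\cosh\pi(r-1)k-\cos ka\bigr).$$
Put $R:=(r+1)^2/r$ and
\begin{align*}
\Phi(k)&:=\frac{\sinh\pi k}{\pi k(1+k^2)}=\int_0^1(1+\cos\pi y)\cosh(\pi ky)\,dy,\\
\Psi(k)&:=\frac{2(\cosh\pi k-1)}{\pi^2k^2}=\int_0^12(1-y)\cosh(\pi ky)\,dy.
\end{align*}
Then
\begin{equation}\label{eq:det}
\frac{p^2-|z|^2}{B_1B_r}
=\pi^2(r-1)^2k^2\bigl(R\,\Phi(k)\Phi(rk)-\Psi((r-1)k)\bigr)-4\sin^2\frac{ka}2 .
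\end{equation}
Since $1+\cos\pi y\geq2(1-y)^2$, the coefficient of $(\pi k)^n/n!$ in
$R\,\Phi(rk)-\Psi((r-1)k)$ is, for even $n\geq2$, at least
$$\frac{2r^n}{(n+1)(n+2)(n+3)}\bigl(2R-(n+3)(1-1/r)^n\bigr).$$
This is positive, because $(n+1)(1-1/r)^n\leq\sum_j(1-1/r)^j=r$ and $r+2\leq 2R$. The
constant coefficient is $R-1$. As $\Phi\geq1$ and $\pi^2(r-1)^2(R-1)=a_*^2$, we obtain
$$p^2-|z|^2\geq(a_*^2-a^2)\,k^2B_1B_r.$$
Moreover $z/p=1+O(k)$ as $k\to0$, while $p\sim(1-r^{-2})|k|$ and $z\to0$ as
$|k|\to\infty$. Hence \eqref{eq:loss} is at least a positive multiple of
$$G:=\int\bigl(|\hat g_+-\hat g_-|^2+\min(k^2,1)|\hat g_+|^2\bigr)dk.$$

Finally, put $\delta=e^{s/r}$ and $\nu=g_+(s)/r$ in the definition of $\mathcal D(u)$.
By Plancherel's theorem,
$$\mathcal D(u)\leq C\sum_\pm\int_0^\infty e^{-3t/r}\Vert g_\pm(\cdot-t)-g_+\Vert_2^2\,dt
\leq CG\int_0^\infty e^{-3t/r}(1+t^2)\,dt.\qedhere$$
\end{proof}

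\subsection{Passing to the circle}
Let $f,g$ be as in Theorem \ref{thm:main}, with lifts $F,G$ of the same translation
number $\rho$. Recall that if one lift is everywhere strictly smaller than another,
then they cannot have the same irrational translation number \cite[Sect.~11.1]{KH}.
Hence for $0\leq t\leq1$ there is a unique $\omega(t)$ such that
$$F_t:=(1-t)F+tG+\omega(t)$$
has translation number $\rho$. The function $\omega$ is Lipschitz and vanishes at $0$
and $1$. The corresponding circle maps $f_t$ lie in $\cC(r,a)$, with uniform constants
in \eqref{eq:type}. \emph{From here until the proof of Theorem \ref{thm:main}, $f$
denotes any of the maps $f_t$, and all constants are independent of $t$.}

We need the following real bounds \cite{He,Sw}; see also \cite{Pe}. For
$x_1<x_2<x_3<x_4$ let
$$\mathrm{Cr}(x_1,x_2,x_3,x_4):=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}.$$

\begin{thm}{\bf (Herman--\'Swi\k{a}tek)}
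Let $f$ be an orientation preserving circle homeomorphism whose rotation number $\rho$
has bounded type. Suppose that
\begin{equation}\label{eq:cr}
\prod_i\frac{\mathrm{Cr}(f(\mathbf x_i))}{\mathrm{Cr}(\mathbf x_i)}\leq Q
\end{equation}
for every finite family of quadruples $\mathbf x_i$ spanning disjoint arcs. Then $f$
is quasisymmetrically conjugate to the rotation by $\rho$, with a constant depending
only on $Q$ and $\rho$.
\end{thm}

Our maps satisfy \eqref{eq:cr}. Indeed, $f'\asymp|x|^{r-1}$, so the maximum of $f'$ on
any arc is comparable to its mean, and each single factor is bounded. On a punctured
neighbourhood of $0$ the Schwarzian derivative $Sf$ is negative, and the factors from
arcs inside it are at most $1$. The arcs outside the neighbourhood are controlled by
the variation of $\log f'$. At most three arcs remain.

Let $d$ be the $f$-invariant metric obtained from the conjugacy. For $n\geq0$ let
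$J_n(x)$ be the open $d$-ball about $x$ of radius $\rho_02^{-n}$, where $\rho_0$ is so
small that $|J_0(x)|<1/4$ for all $x$. Thus $f(J_n(x))=J_n(f(x))$. Put
$\ell_n:=|J_n(0)|$; then $|J_n(c)|\asymp\ell_n^r$. By quasisymmetry, adjacent or
overlapping arcs of comparable $d$-length have comparable length, and we can fix
$\theta<1$ such that
\begin{equation}\label{eq:geom}
C^{-(n-l)}\leq\frac{|J_n(x)|}{|J_l(x)|}\leq C\theta^{2(n-l)}\quad(n\geq l),
\qquad \ell_n^{\,\ee}\leq C\theta^{2n}.
\end{equation}
Since $\rho$ has bounded type, every orbit enters $J_n(0)$ within $C2^n$ steps, and the
balls $J_n(f^ix)$, $0\leq i\leq C2^n$, have bounded overlap.

For continuous $v$ with $v(0)=0$ we define, with $\Vert\cdot\Vert_I$ the supremum on $I$,
\begin{align*}
M_n(v)&:=\sup_x\ \inf_{A\text{ affine}}\ \Vert v-A\Vert_{J_n(x)}/|J_n(x)|,\\
N_n(v)&:=\inf_\nu\ \Vert v-\nu x\Vert_{J_n(0)}/\ell_n,\\
\sigma_n(v)^2&:=\inf_\nu\ \ell_n^{-3}\int_{J_n(0)}|v-\nu x|^2dx .
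\end{align*}
Note that $N_n\leq2M_n$. We put $M_{-1}:=\Vert v\Vert_\infty$, write
$M=(M_n)_{n\geq-1}$, and let
$$\hM_n:=\sum_{l=-1}^n\theta^{n-l}M_l.$$
The norm $\Vert M\Vert_{\ell^\infty}$ is equivalent to the Zygmund norm
$\Vert v\Vert_Z$. We use the standard embeddings
$H^{3/2}(\TT)\subset Z\subset C^\gamma$ for $\gamma<1$, the second of which is compact.

\begin{prop}\label{prop:energy}
Fix $\gamma<1$ with $2r(1-\gamma)<\ee$. Then $T$ is bounded on $H^{3/2}(\TT)$, and
\begin{equation}\label{eq:energy}
E(Tw)+C^{-1}\sum_n\sigma_n(Tw)^2\leq E(w)+C\Vert w\Vert_{C^\gamma}^2 .
\end{equation}
\end{prop}

\begin{proof}
We start with changes of coordinates on the line. For $U,w\in C_c^\infty(\RR)$ let
$[U,w]:=Uw'-U'w$. After symmetrization, $E([U,w],w)$ is a constant multiple of
$\iint m(\xi,\zeta)\hat U(\xi-\zeta)\hat w(\zeta)\overline{\hat w(\xi)}\,d\xi\,d\zeta$,
where
$$m(\xi,\zeta)=(2\zeta-\xi)|\xi|^3-(2\xi-\zeta)|\zeta|^3.$$
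If $\xi\zeta\geq0$, then $|m|=|\xi-\zeta|^3|\xi+\zeta|$. Otherwise
$|m|\leq C|\xi-\zeta|^4$. Therefore
\begin{equation}\label{eq:comm}
|E([U,w],w)|\leq C_U\Vert w\Vert_{H^{1/2}}^2.
\end{equation}
If $U$ is supported in $[-2,2]$ and $w(0)=0$, we may replace the $H^{1/2}$ norm by the
H\"older seminorm $[w]_\gamma$. To see this, apply \eqref{eq:comm} to a cutoff $w_0$ of
$w$ which agrees with $w$ on $[-3,3]$. The kernel of $|D|^3$ is a multiple of
$|x-y|^{-4}$ off the diagonal, so $|D|^3(w-w_0)$ and its derivative are
$O([w]_\gamma)$ on $[-2,2]$. An integration by parts then bounds the remaining term.

Let $\psi$ be a diffeomorphism of $\RR$ which is the identity outside a compact set.
Put $\psi_s:=(1-s)\,\mathrm{id}+s\psi$. Then $w_s:=\psi_s^*w$ satisfies
$\dot w_s=[U_s,w_s]$ with $U_s=\dot\psi_s/\psi_s'$. For smooth $\psi$, \eqref{eq:comm}
gives
\begin{equation}\label{eq:smooth}
|E(\psi^*w)-E(w)|\leq C\Vert w\Vert^2_{H^{1/2}}.
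\end{equation}
Suppose instead that $\psi$ is smooth only off $0$, that
$|(\psi-\mathrm{id})^{(i)}|\leq C_i|x|^{1+\ee/r-i}$, and that
$w\in C_c^\infty(\RR\setminus\{0\})$. Cut $U_s$ into dyadic pieces and rescale the
piece at $|x|\asymp2^{-j}$ to unit scale. The rescaling $w\mapsto2^jw(2^{-j}\cdot)$
preserves $E$ and multiplies $[w]_\gamma$ by $2^{j(1-\gamma)}$. The rescaled piece and
all its derivatives are $O(2^{-j\ee/r})$. As $[w_s]_\gamma\leq C[w]_\gamma$, we get
\begin{equation}\label{eq:conormal}
|E(\psi^*w)-E(w)|\leq C\sum_{j\geq0}2^{-j\ee/r}\,2^{2j(1-\gamma)}[w]_\gamma^2
\leq C[w]_\gamma^2 .
\end{equation}

Now we turn to the circle. By \eqref{eq:type}, $T$ is bounded from $C^\gamma$ to
$C^{1-r(1-\gamma)}$, hence to $H^{1/2}$. We may assume that $w(c)=0$. The space
$C_c^\infty(\TT\setminus\{c\})$ is dense among such $w$, because the only elements of
$H^{-3/2}$ supported at $c$ are the multiples of $\delta_c$. So it is enough to prove
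\eqref{eq:energy} for $w$ in this space.

Choose smooth $\chi_1,\chi_2$ with $\chi_1^2+\chi_2^2=1$, where $\chi_1$ equals $1$
near $c$ and has small support. The double commutators $[\chi_i,[\chi_i,|D|^3]]$ are
pseudodifferential operators of order one, so
$$E(w)=E(\chi_1w)+E(\chi_2w)+O(\Vert w\Vert_{H^{1/2}}^2).$$
The functions $\chi_i\circ f$ are also smooth, and thus
$$E(Tw)=E(f^*(\chi_1w))+E(f^*(\chi_2w))+O(\Vert Tw\Vert_{H^{1/2}}^2).$$
On a fixed proper arc the energies of $\TT$ and of $\RR$ differ by a form with smooth
kernel, so we may compute these four terms on the line. The terms with $\chi_2$ are
compared by \eqref{eq:smooth}. Near $0$ we have $f=c+\lambda\,\psi\circ P$ with $\psi$
as in \eqref{eq:conormal}, and affine maps preserve $E$. So \eqref{eq:conormal} and
Proposition \ref{prop:model} give, for $u:=f^*(\chi_1w)$,
$$E(u)+C^{-1}\mathcal D(u)\leq E(\chi_1w)+C\Vert w\Vert_{C^\gamma}^2.$$
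We have $u=Tw$ near $0$. For all but boundedly many $n$, the number $\sigma_n(Tw)^2$ is
therefore at most a constant times the part of $\mathcal D(u)$ coming from
$\ell_n\leq\delta\leq2\ell_n$, and these ranges have bounded overlap. The other
$\sigma_n(Tw)$ are $O(\Vert Tw\Vert_\infty)$.
\end{proof}

\subsection{Transport along orbits}
A \emph{bump of level $m\geq1$} is a function $Y\in C_c^\infty(J_m(c))$. Its size is
$|Y|:=|J_m(c)|^2\Vert Y'''\Vert_\infty$. A bump of level $0$ is any smooth function on
$\TT$, with $|Y|:=\Vert Y\Vert_{C^3}$. Uniformly in $m$ we have
\begin{equation}\label{eq:pair}
\Vert Y\Vert_Z\leq C|Y|,\qquad |E(v,Y)|\leq C\Vert v\Vert_Z|Y|.
\end{equation}
The first bound is clear. For the second, let $\delta=|J_m(c)|$. The Littlewood--Paley
pieces satisfy $\Vert\Delta_jv\Vert_\infty\leq C2^{-j}\Vert v\Vert_Z$ and
$\Vert\Delta_jY\Vert_1\leq C|Y|\min(\delta^2,8^{-j}/\delta)$, and
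$\sum_j4^j\min(\delta^2,8^{-j}/\delta)$ is bounded.

\begin{prop}\label{prop:transport}
Let $Y$ be a bump of level $m$, let $0<\kappa\leq1$, and let $v$ be continuous with
$v(0)=0$ and $v=\kappa T(v-Y)$. Let $n\geq3$. In (1) and (2) suppose that
$f^ix\notin J_{n-2}(0)$ for $0\leq i<k$, and put $I_i:=J_n(f^ix)$.
\begin{enumerate}
\item On $I_0$ we have $Df^k\asymp|I_k|/|I_0|$, and
$|D^jf^k|\leq C|I_k|/|I_0|^j$ for $j=2,3$.
\item If $A$ is affine and $\Vert v-A\Vert_{I_k}\leq\eta|I_k|$, then
$V:=v-\kappa^k(f^k)^*(v-A)$ is smooth on $I_0$, and
$$|I_0|^2\Vert V'''\Vert_{I_0}\leq C\bigl(\eta+\hM_n+\theta^{|n-m|}|Y|\bigr).$$
\item For $s\geq1$ we have, with $C$ independent of $s$,
$$M_{n+s}\leq C_sN_{n-3}+C\theta^s\bigl(\hM_n+\theta^{|n-m|}|Y|\bigr).$$
\item If $\Vert v\Vert_Z<\infty$, then
$\Vert M\Vert_{\ell^2}\leq C\bigl(\Vert\sigma\Vert_{\ell^2}+\Vert v\Vert_\infty+|Y|\bigr)$.
\end{enumerate}
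\end{prop}

\begin{proof}
(1) We have $k\leq C2^n$. For $i<k$ let $l(i)$ be the largest $l$ with
$f^ix\in J_l(0)$, or $0$ if there is none. The distance from $J_{n-1}(f^ix)$ to $0$ is
comparable to $\ell_{l(i)}$. Put $L_i:=|I_i|/\ell_{l(i)}$. Bounded overlap gives
$\sum_{l(i)=l}L_i\leq C$, so by \eqref{eq:geom}
\begin{equation}\label{eq:sum}
\sum_{l(i)=l}L_i^2\leq C\theta^{2(n-l)}.
\end{equation}

Let $y\in J_{n-1}(x)$, and choose $y<y_1<y_2$ with $d(y,y_1)=d(y_1,y_2)=\rho_02^{-n}$.
The first $k$ images of $[y,y_2]$ split into boundedly many disjoint families. Apply
\eqref{eq:cr} to the images of $(y,y+\delta,y_1,y_2)$ and let $\delta\to0$. This gives
$Df^i(y)\leq C|I_i|/|I_0|$ for $i\leq k$.

Since $|Sf(y)|\leq C/y^2$, the chain rule and \eqref{eq:sum} now give
$|Sf^k|\leq C|I_0|^{-2}$ on $J_{n-1}(x)$. The function $q:=D^2f^k/Df^k$ solves
$q'=q^2/2+Sf^k$ on this arc without blowing up. Hence $|q|\leq C/|I_0|$ on $I_0$, and
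(1) follows.

(2) Put $V_i:=v-\kappa^{k-i}(f^{k-i})^*(v-A)$ on $I_i$. Then $V_k=A$ and
$V_i=\kappa f^*(V_{i+1}-Y-b)$ with a constant $b$. So all $V_i$ are smooth, and
differentiation gives
\begin{equation}\label{eq:third}
V_i'''=\kappa\,(f')^2\,(V_{i+1}-Y)'''\circ f-2Sf\cdot V_i'-(Sf)'\,V_i.
\end{equation}
By \eqref{eq:type}, $Sf(y)=(1-r^2)/(2y^2)+O(|y|^{\ee-2})$, and this expansion can be
differentiated. If we represent $I_i$ in $[-3/4,3/4]$, the last two terms of
\eqref{eq:third} are together at most
$$Cy^{-2}\bigl(|V_i'-V_i/y|+|y|^\ee|V_i/y|\bigr).$$

Let $z:=\max_i|I_i|^2\Vert V_i'''\Vert_{I_i}$, which is finite, and let $\nu_i$ be the
slope of the best affine approximation to $v$ on $I_i$. By (1),
$\Vert V_i-v\Vert_{I_i}\leq C\eta|I_i|$. Interpolation gives, for every $\delta>0$,
$$\Vert V_i'-\nu_i\Vert_{I_i}\leq\delta z+C_\delta(\eta+M_n).$$
The slopes of the best approximations on nested balls of levels $j$ and $j+1$ differ
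by at most $C(M_j+M_{j+1})$. With $l=l(i)$ and $v(0)=0$ we get, for $y\in I_i$,
$$|\nu_i-v(y)/y|\leq C\sum_{j=l-1}^nM_j,\qquad
|y|^\ee|v(y)/y|\leq C\theta^{2l}\sum_{j=-1}^lM_j.$$
Now iterate \eqref{eq:third}, using (1) and \eqref{eq:sum}:
\begin{multline*}
z\leq C\sum_{l=0}^n\theta^{2(n-l)}\Bigl(\delta z+C_\delta(\eta+M_n)
+\sum_{j=l-1}^nM_j+\theta^{2l}\sum_{j=-1}^lM_j\Bigr)\\
+C\sum_{i=1}^k|I_i|^2\Vert Y'''\Vert_{I_i}.
\end{multline*}
The first line is at most $C\delta z+C_\delta(\eta+\hM_n)$. The last sum vanishes if
$m\geq n$. Otherwise it is at most $C\theta^{n-m}|Y|$, by bounded overlap and
\eqref{eq:geom}. It remains to choose $\delta$ small.

(3) Given $x$, let $k\geq 0$ be its first entry time into $J_{n-2}(0)$. Then
$I_k\subset J_{n-3}(0)$, and (2) applies with $\eta\leq CN_{n-3}\leq C\hM_n$. By
interpolation,
$$|I_0|\,\Vert V''\Vert_{I_0}\leq C\bigl(\hM_n+\theta^{|n-m|}|Y|\bigr).$$
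On $J_{n+s}(x)$ approximate $V$ by its tangent at $x$, and use
$|v-V|\leq C\eta|I_0|$ and \eqref{eq:geom}.

(4) Let $y\in J_n(0)$ and $j\geq1$. On $J:=J_{n+j}(y)$ the function $v-\nu x$ is within
$M_{n+j}|J|$ of an affine function. The supremum of the latter on $J$ is controlled by
its quadratic mean on $J\cap J_n(0)$. Hence
$$N_n\leq C_j\sigma_n+C\theta^jM_{n+j}.$$
Insert this into (3), and bound the first terms of $M$ by $C_s\Vert v\Vert_\infty$. If
we choose first $s$ and then $j$ large, we obtain $M\leq KM+M'$ termwise. Here $K$ is a
positive linear operator of norm at most $1/2$ on both $\ell^2$ and $\ell^\infty$, and
$\Vert M'\Vert_{\ell^2}\leq C(\Vert\sigma\Vert_{\ell^2}+\Vert v\Vert_\infty+|Y|)$. Since
$M$ is bounded, $M\leq\sum_iK^iM'$.
\end{proof}

\subsection{Solving the linear equation}
We will twice use the following decomposition. Suppose that $W$ is compactly supported
in $J_n(c)$, is smooth off $c$, and satisfies $|W^{(i)}(x)|\leq C|x-c|^{1+\ee/r-i}$ for
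$i\leq3$. A partition of unity and \eqref{eq:geom} give
\begin{equation}\label{eq:split}
W=\sum_{m\geq n}W_m,\qquad W_m\text{ a bump of level }m,\qquad|W_m|\leq C\theta^{2m}.
\end{equation}

\begin{prop}\label{prop:solve}
\begin{enumerate}
\item For any $Y$, equation \eqref{eq:main} has at most one solution $(v,b)$ with $v$
continuous.
\item If $Y$ is a bump, then there is such a solution, and
$\Vert M(v)\Vert_{\ell^2}\leq C|Y|$.
\item There is $\vartheta<1$ such that $M_n(v)\leq C\vartheta^{n-m}|Y|$ whenever $Y$ is
a bump of level $m\leq n$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Suppose that $v\circ f=f'v+b$ and $v(0)=0$. If $b>0$, then $v(f^j(0))\geq b$ for all
$j\geq1$ by induction. This is impossible, since the orbit of $0$ is dense. The same
argument excludes $b<0$. So $b=0$, and $v$ vanishes on a dense orbit.

(2) Let $0<\kappa<1$, and suppose that $v\in H^{3/2}$ solves $v=\kappa T(v-Y)$. By
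\eqref{eq:energy},
$$E(v)+C^{-1}\Vert\sigma(v)\Vert_{\ell^2}^2\leq E(v-Y)+C\Vert v-Y\Vert_{C^\gamma}^2.$$
The finite term $E(v)$ cancels, and \eqref{eq:pair} gives
$$\Vert\sigma(v)\Vert_{\ell^2}^2\leq
C\bigl(\Vert v\Vert_Z|Y|+|Y|^2+\Vert v\Vert_{C^\gamma}^2\bigr).$$
We combine this with Proposition \ref{prop:transport}(4) and with
$\Vert v\Vert_{C^\gamma}\leq\delta\Vert v\Vert_Z+C_\delta\Vert v\Vert_\infty$. The result is
\begin{equation}\label{eq:apriori}
\Vert M(v)\Vert_{\ell^2}\leq C(\Vert v\Vert_\infty+|Y|).
\end{equation}

We claim that $\Vert v\Vert_\infty\leq C|Y|$ for all $\kappa$ close to $1$, uniformly in
$t$ and in the level of $Y$. Otherwise there are solutions with $\kappa_j\to1$,
$t_j\to t$, $\Vert v_j\Vert_\infty=1$ and $|Y_j|\to0$. By \eqref{eq:apriori} a
subsequence converges uniformly. Its limit is a nonzero solution of \eqref{eq:main} for
$f_t$ with $Y=0$, contrary to (1).

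In particular, $1-\kappa T$ is injective on $H^{3/2}$ for $\kappa$ close to $1$. For
every $\kappa\in[0,1)$, \eqref{eq:energy} implies
$$(1-\kappa)E(v)^{1/2}\leq E(v-\kappa Tv)^{1/2}+C\Vert v\Vert_{C^\gamma}.$$
So these operators are semi-Fredholm, and by continuity in $\kappa$ their index is zero.
Thus $v=\kappa T(v-Y)$ is solvable for $\kappa$ close to $1$. A uniform limit of such
solutions, along a sequence $\kappa\to1$, has the required properties.

(3) The idea is to remove the large scales from $v$ and to apply (2) to what is left.
Let $|Y|=1$ and $n\geq m+4$, and put $\Gamma_n:=\hM_n+\theta^{n-m}$. Choose $A(x)=\nu x$
with
$$\Vert v-A\Vert_{J_{n-4}(0)}\leq C\hM_n\ell_n,\qquad|\nu|\leq Cn.$$
Choose $\chi\in C_c^\infty(J_{n-3}(0))$ with $0\leq\chi\leq1$, $\chi=1$ on $J_{n-2}(0)$,
and $|\chi^{(i)}|\leq C\ell_n^{-i}$ for $i\leq3$. Define
$$\pi_k:=(\chi\circ f^k)\prod_{i<k}(1-\chi\circ f^i),\qquad
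w:=\sum_{k\geq0}\pi_k\,(f^k)^*(v-A).$$
The $\pi_k$ form a finite smooth partition of unity, and every point in the support of
$\pi_k$ satisfies the hypothesis of Proposition \ref{prop:transport}(1). Thus $w$ is
continuous, and
$$w=\chi\,(v-A)+(1-\chi)f^*w.$$
In particular $w=v-A$ on $J_{n-2}(0)$.

Write $f_*u:=(f'u)\circ f^{-1}$ and $\tilde\chi:=\chi\circ f^{-1}$. Then
$w\circ f-f'w=\tilde Y\circ f$, where $\tilde Y=\tilde\chi\,(w-f_*(v-A))$. Since
$f_*v=v-Y-b$, we can write
$$\tilde Y=\tilde\chi\,W-\tilde\chi\sum_k\pi_kR_k,$$
with
\begin{align*}
W&:=f_*A-r\nu(x-c),\\
R_k&:=\bigl(v-(f^k)^*(v-A)\bigr)-Y-b-r\nu(x-c).
\end{align*}
By \eqref{eq:type} and \eqref{eq:split}, $\tilde\chi W$ is a series of bumps of total
size at most $Cn\theta^{2n}\leq C\Gamma_n$.

Let $x$ lie in the support of $\tilde\chi\pi_k$, and put $I:=J_n(x)$. Proposition
\ref{prop:transport}(2) gives $|I|^2\Vert R_k'''\Vert_I\leq C\Gamma_n$. The identity
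$$R_k=f_*(v-A)-(f^k)^*(v-A)+W$$
gives $\Vert R_k\Vert_I\leq C\Gamma_n|I|$, and interpolation bounds the first two
derivatives. An orbit visits $J_{n-3}(0)$ boundedly often in $C2^n$ steps. So only
boundedly many $\pi_k$ are nonzero near $x$, and each has boundedly many nonconstant
factors there. By Proposition \ref{prop:transport}(1),
$|(\tilde\chi\pi_k)^{(i)}(x)|\leq C|I|^{-i}$ for $i\leq3$. Altogether,
$\tilde\chi\sum_k\pi_kR_k$ is a bump of level $n-3$ and of size at most $C\Gamma_n$.

By (1), $w$ is the sum of the solutions belonging to these bumps. So (2) gives
$\Vert M(w)\Vert_{\ell^2}\leq C\Gamma_n$, and hence
$$\sum_{j\geq n}N_j(v)^2=\sum_{j\geq n}N_j(w)^2\leq C\Gamma_n^2.$$
Put $\Sigma_n:=\sum_{j\geq n}\hM_j^2$, which is bounded by (2), and let $n':=n+s+3$. From
$\hM_j=\theta\hM_{j-1}+M_j$ and Proposition \ref{prop:transport}(3) we get
$$\Sigma_{n'}\leq C\hM_{n'}^2+C\sum_{j>n'}M_j^2
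\leq C\hM_{n'}^2+C_s\Gamma_n^2+C\theta^{2s}\Sigma_{n+3}.$$
We have $\hM_j\leq C_s\hM_{n'}$ for $n\leq j\leq n'$. So for a fixed large $s$ the last
term can be absorbed, and
$$\Sigma_{n'}\leq C\bigl(\hM_{n'}^2+\theta^{2(n'-m)}\bigr).$$
Therefore $\Sigma_{n'+1}\leq(1-1/C)\Sigma_{n'}+\theta^{2(n'-m)}$ for all $n'\geq m+s+7$,
which gives the exponential decay.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First let $r>1$, and put $Y_t:=(G-F)\circ f_t^{-1}$. Since $F$ and $G$ have the same
type, $Y_t$ is a smooth function plus a function $W$ as in \eqref{eq:split}. We apply
Proposition \ref{prop:solve} to each bump and add the solutions. This gives $v_t$ and
$b_t$ with
\begin{equation}\label{eq:vt}
v_t\circ F_t-F_t'\,v_t=G-F+b_t,\qquad v_t(0)=0,
\end{equation}
and $M_n(v_t)$ decays exponentially, uniformly in $t$. By \eqref{eq:geom} the second
differences of $v_t$ with step $\delta$ are $O(\delta^{1+\alpha})$ for some
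$\alpha\in(0,1)$. So the $v_t$ are bounded in $C^{1+\alpha}$. By uniqueness, $v_t$ and
$b_t$ depend continuously on $t$.

Next we identify $b_t$. For small $\tau$ let $H:=\mathrm{id}+\tau v_t$. By
\eqref{eq:vt} we have, uniformly on $\RR$,
$$H\circ F_t\circ H^{-1}-F_{t+\tau}=\tau b_t-\bigl(\omega(t+\tau)-\omega(t)\bigr)+o(\tau).$$
Both lifts on the left have translation number $\rho$, so their difference vanishes
somewhere. Hence $\omega'(t)=b_t$, and the right side of the first equation in
\eqref{eq:vt} is $\dot F_t$.

Let $h_t$ be the flow defined by $\dot h_t=v_t\circ h_t$ and $h_0=\mathrm{id}$. It
consists of $C^{1+\alpha}$ diffeomorphisms fixing $0$. Both $F_t(h_t(x))$ and
$h_t(F(x))$ solve $\dot y=v_t(y)$ with $y(0)=F(x)$. So they coincide, and $h:=h_1$ is the
desired conjugacy.

If $r<1$, then the inverse maps have type $(1/r,-a/r)$ at $f(0)$ and $g(0)$. Since
$a_*(1/r)=a_*(r)/r$, the first case applies to them after conjugation by rotations. It
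gives a conjugacy which takes $f(0)$ to $g(0)$, and hence $0$ to $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:mixed}]
We use induction on $N$. For $N\geq1$ choose a circle homeomorphism $\phi_f$ which fixes
$0$, differs from $f$ by a constant near $f^N(0)$, and is smooth with positive derivative
elsewhere. Conjugation by $\phi_f$ removes the last singular point and changes the type
of the preceding one to $(r_Nr_{N-1},\,a_N+r_Na_{N-1})$. Do the same for $g$, and let
$\tilde h$ be the conjugacy between the new maps. Then
$h:=\phi_g^{-1}\circ\tilde h\circ\phi_f$ conjugates $f$ to $g$.

Near $f^N(0)$ it has, up to translations, the form $P^{-1}\circ H\circ P$. Here
$P=P_{r_N,a_N}$, and $H$ fixes $0$ and has a positive H\"older continuous derivative. The
derivative of this composition at $x$ is $H'(y)(H(y)/y)^{1/r_N-1}$ with $y=P(x)$, which
is again positive and H\"older continuous.
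\end{proof}

\section{Quantitative considerations}

\subsection{Examples}
Every type is realized by the maps
\begin{equation}\label{eq:normal}
x\mapsto\omega+\frac{x^r}{x^r+e^{a/2}(1-x)^r}\pmod 1,\qquad 0\leq x\leq1,
\end{equation}
and every irrational rotation number occurs for exactly one $\omega\in\TT$. Under
\eqref{eq:cond}, these maps are therefore $C^{1+\alpha}$ normal forms for all maps of
bounded type in $\cC(r,a)$.

The theorem allows the one-sided coefficients to differ by any factor smaller than
$e^{a_*(r)}$. Some rounded values are
$$\begin{array}{c|ccccc}
r&1/2&3/2&2&3&5\\ \hline
a_*(r)&2.94&2.80&5.88&13.08&31.29\\
e^{a_*(r)}&19&16&357&4.8\cdot10^5&3.9\cdot10^{13}
\end{array}$$

\subsection{Failure of the energy inequality}
The constant $a_*(r)$ cannot be increased in Proposition \ref{prop:model}. Indeed,
\eqref{eq:det} gives
$$p^2-|z|^2=\frac{a_*(r)^2-a^2}{\pi^2r^3}\,k^2+O(k^4).$$
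For $|a|>a_*(r)$ this is negative at small $k\neq 0$. By \eqref{eq:loss}, $P^*$ then
increases the energy of some vector fields for which $w(x)/x$ varies slowly in $\log|x|$.
This marks the limit of our method. It does not show that rigidity fails, and we do not
know whether Theorem \ref{thm:main} holds for all $a$.

\end{document}
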